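\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Fac}[Thm]{Fact}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{DefProp}[Thm]{Definition-Proposition}
\newtheorem{Claim}[Thm]{Claim}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Step}{Step}
\newtheorem{ntt}{Notations}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sto}{\rightsquigarrow}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Collapsed limits of K\"ahler manifolds]
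{Collapsed limits of K\"ahler manifolds \\
- Hodge theory and holonomy in unbounded dimension -}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Hodge theory in degree one, abelian and non-abelian, passes to smooth measured Gromov-Hausdorff limits of compact K\"ahler manifolds with Ricci curvature bounded below. No bound on the dimensions is needed. Such a limit fibres over a real torus, the rest of its first cohomology has a complex structure, and its strongly irreducible flat bundles admit the Hitchin-Simpson deformation.

We then determine, up to finite covers, which locally symmetric spaces of non-compact type and which three-manifolds with infinite fundamental group are limits. We also determine which closed Ricci-flat manifolds are limits of Ricci-flat K\"ahler manifolds.
\end{abstract}

\tableofcontents

\section{Introduction}

The starting point of this paper is \cite{Od2}. There Odaka showed that degenerating principally polarized abelian varieties of diameter one collapse to real flat tori. He also glued the resulting compactifications of $A_g$, for all $g$, into a single ``infinite join''. We study the question behind that construction: \textit{which spaces are limits of K\"ahler manifolds, if we keep only a lower Ricci bound and let the dimension grow?}

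Let $(Y,g)$ be a closed connected Riemannian manifold with a smooth probability measure $\mu=e^{-V}{\it vol}_g$. We call it a \textit{K\"ahler limit} if it is the measured Gromov-Hausdorff limit of compact connected K\"ahler manifolds $X_i$, with their normalized volumes, such that $\Ric(X_i)\ge K$ for some $K\in\R$. The dimensions of the $X_i$ are arbitrary. The structure theory of \S2 has the following outcome.

\begin{Thm}[{cf., \ref{abelian}, \ref{nonabelian}, \ref{rigid}}]\label{intro1}
Let $Y$ be a K\"ahler limit.
\begin{enumerate}[(i)]
\item There is a fibre bundle $Y\to T^r$ over a real torus, $r\ge0$, with
$$H^1(Y,\R)=H^1(T^r,\R)\oplus\cH_c,$$
where $\cH_c$ has a complex structure $P$ with $\alpha\cup P\alpha\ne0$ for $\alpha\neq0$. In particular, $b_1(Y)$ is even or $Y$ fibres over the circle.
\item The Hitchin-Simpson circle of deformations exists on $Y$ for every strongly irreducible representation $\pi_1(Y)\to SL_N(\C)$. If such a representation is locally rigid, it preserves a non-degenerate Hermitian form.
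\end{enumerate}
\end{Thm}

Here \textit{strongly irreducible} means irreducible on every subgroup of finite index. The real tori of \cite{Od2} thus account for the whole failure of Hodge theory on $H^1$. A curvature bound is indispensable, since the rescaled hyperbolic curves of \cite{Od1} collapse to graphs, which have free fundamental groups.

In \S3 we obtain three classifications.

\begin{Thm}\label{intro2}
\begin{enumerate}[(i)]
\item (cf., \ref{locsym}) A closed locally symmetric space of non-compact type has a finite cover which is a K\"ahler limit, for some metric and measure, if and only if it is locally Hermitian.
\item (cf., \ref{three}) A closed three-manifold with infinite fundamental group has such a cover if and only if it is finitely covered by the product of a surface and a circle.
\item (cf., \ref{CY}) A closed Ricci-flat manifold is a limit of Ricci-flat K\"ahler manifolds if and only if the non-Euclidean factor of its universal cover has a K\"ahler structure preserved by the deck group.
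\end{enumerate}
\end{Thm}

For instance, no metric on a closed real hyperbolic manifold of dimension at least three makes it a K\"ahler limit. Likewise, no metric of holonomy $G_2$ or ${\it Spin}(7)$ is a limit of Calabi-Yau manifolds, whatever their dimensions.

Non-collapsed limits of K\"ahler manifolds are complex spaces \cite{DS}, \cite{LS}, \cite{DL}. Collapsed ones have mostly been studied along algebraic degenerations and fibrations (cf., \cite{GW}, \cite{KS}, \cite{OO}). The closest precedent for Theorem \ref{intro2} (ii) is the work of Biswas-Mj-Seshadri \cite{BMS}, after Dimca-Suciu \cite{DiS}, on three-manifold groups which are quotients of K\"ahler groups by finitely generated subgroups. In bounded dimension, results of that kind can be combined with the Margulis lemma of Kapovitch-Wilking \cite{KW} to restrict $\pi_1(Y)$. In unbounded dimension that lemma is unavailable. The mere fact that $\pi_1(Y)$ is a quotient of a K\"ahler group says nothing, as every finitely generated group is a quotient of a surface group.

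Our substitute is analytic. The complex structures converge to a skew endomorphism $P$ of $T^*Y$ of norm at most one. The main new point, Lemma \ref{key}, is a differential inequality for the length which a one-form loses under $P$. It shows that a harmonic form loses length either everywhere or nowhere.

\begin{Rem}
We do not obtain a complete list of K\"ahler limits. We assume throughout that the limit is smooth, and we do not decide whether the round $S^3$ is a limit of Calabi-Yau manifolds.
\end{Rem}

The appendix constructs the maps $X_i\to Y$ used throughout. It does not involve the K\"ahler condition, and a reader who accepts Proposition \ref{maps} can omit it.

\section{Passing Hodge theory to the limit}

\subsection{The limit of the complex structures}

\begin{ntt}
We fix a K\"ahler limit $(X_i,\mu_i)\to(Y,g,\mu)$ with $\Ric(X_i)\ge K$, and pass to subsequences freely. Integrals and $L^p$-norms refer to $\mu_i$ or $\mu$. The adjoint of $d$ is $\delta$, and $\Delta=-\delta d$ on functions. We put $\Ric_\mu=\Ric_g+\Hess V$ and identify vectors with one-forms. Constants $C$ do not depend on $i$.

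Given maps $F_i\colon X_i\to Y$ and a covariant tensor $\alpha$ on $Y$, we write $\hat\alpha=F_i^*\alpha$. For $h_i\in L^2(X_i)$ and $h\in L^2(Y)$, the strong convergence $h_i\sto h$ means that $\|h_i-\hat u\|_2\to\|h-u\|_2$ for all continuous $u$ on $Y$. It is compatible with sums, and with products of uniformly bounded sequences.
\end{ntt}

\begin{Prop}\label{maps}
There are smooth maps $F_i\colon X_i\to Y$, surjective on $\pi_1$ and with $F_{i*}\mu_i\to\mu$, such that the following hold for all $u,v,\chi\in C^\infty(Y)$ with $\chi\ge0$.
\begin{enumerate}[(a)]
\item The functions $|d\hat u|$ and $|\Delta\hat u|$ are uniformly bounded.
\item We have $\ip{d\hat u}{d\hat v}\sto\ip{du}{dv}$ and $\Delta\hat u\sto\Delta u$.
\item We have
$$\limsup_i\int\hat\chi\,|\Hess\hat u|^2\le\int\chi\bigl(|\Hess u|^2+(\Ric_\mu-Kg)(du,du)\bigr).$$
\item If $h_i$ is bounded in $W^{1,2}(X_i)$, then $h_i\sto h\in W^{1,2}(Y)$ along a subsequence. The first positive eigenvalue of $X_i$ is bounded away from zero.
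\item If $h_i\ge0$ and $\Delta h_i\ge-Ch_i$, then $\|h_i\|_\infty\le C'\|h_i\|_2$. If $|\Delta h_i|\le C$ and $\|h_i\|_2\to0$, then $\|h_i\|_\infty\to0$.
\end{enumerate}
Moreover, every finite connected cover of $Y$ is a K\"ahler limit.
\end{Prop}

Let us record some consequences. A smooth one-form $\alpha$ on $Y$ is a finite sum of forms $u\,dv$. Hence $\hat\alpha$ and $\delta\hat\alpha$ are uniformly bounded, $\nabla\hat\alpha$ is bounded in $L^2$, and
$$\ip{\hat\alpha}{\hat\beta}\sto\ip\alpha\beta,\qquad \delta\hat\alpha\sto\delta\alpha.$$
In the situation of (d), integration by parts gives $\int\ip{dh_i}{\hat\alpha}\to\int\ip{dh}\alpha$.

The complex structure $J$ of $X_i$ is parallel, and $Jd\hat v$ is coclosed. So $J\hat\alpha$ satisfies the same three bounds as $\hat\alpha$. For one-forms $a,b$ we have $\delta(a\wedge b)=(\delta a)b-(\delta b)a-[a,b]$, and therefore
\begin{equation}\label{wedge}
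\|\delta(a\wedge b)\|_2\le C\quad\text{if each of $a,b$ has the form }\hat\alpha+J\hat\beta.
\end{equation}

\begin{DefProp}\label{P}
There is a skew endomorphism $P$ of $T^*Y$, of class $W^{1,2}$ and of operator norm at most one, such that $\ip{J\hat\alpha}{\hat\beta}\sto\ip{P\alpha}\beta$ for all smooth $\alpha,\beta$. Define $\Lambda$ on two-forms by $\Lambda(\alpha\wedge\beta)=\ip{P\alpha}\beta$. Then
\begin{equation}\label{stokes}
\int\Lambda(d\eta)=0\quad\text{for every smooth one-form }\eta.
\end{equation}
We call $w_\alpha:=|\alpha|^2-|P\alpha|^2$ the \emph{defect} of $\alpha$.
\end{DefProp}

\begin{proof}
The functions $\ip{J\hat\alpha}{\hat\beta}$ are bounded in $W^{1,2}$. Apply \ref{maps} (d) to a finite set of generators of the module of one-forms. The limit pairing is skew, $C^\infty(Y)$-bilinear and bounded by $|\alpha||\beta|$, so it defines $P$. For $\eta=u\,dv$, equation \eqref{stokes} is the limit of $\int\ip{Jd\hat u}{d\hat v}=0$.
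\end{proof}

The Hermitian form $g^{-1}+\sqrt{-1}P$ corresponds to the limiting complex Gram matrix which H.~Wang \cite{HW} uses in fixed dimension. Since $1+P^2\ge0$, we have $w_\alpha=0$ exactly where $P^2\alpha=-\alpha$. Expanding the square gives
\begin{equation}\label{defect}
|J\hat\alpha-\hat\gamma|^2\sto w_\alpha+|P\alpha-\gamma|^2.
\end{equation}
So the defect measures the part of $J\hat\alpha$ which points in the collapsed directions.

\begin{Ex}\label{example}
Let $Z$ be a compact K\"ahler manifold. As $\varepsilon\to0$, the manifolds $Z\times\C^r/(\Z^r+\sqrt{-1}\,\varepsilon\Z^r)$ converge to $Z\times T^r$. Here $P$ is the complex structure on $Z$ and is zero on $T^r$.
\end{Ex}

\subsection{A dichotomy for the defect}

\begin{Def}
A smooth one-form $\alpha$ on an open set $U\subset Y$ is \textit{admissible} if each point of $U$ has a neighborhood $U'$ such that there are closed one-forms $\theta_i$ on $F_i^{-1}(U')$ with $\|J\hat\alpha-\theta_i\|_2\to0$ there.
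\end{Def}

\begin{Lem}\label{key}
Let $\alpha$ be admissible on a connected open set $U$. Then $w_\alpha$ is locally Lipschitz, and it is either everywhere positive or identically zero. In the second case $P\alpha$ is closed.
\end{Lem}

\begin{proof}
Write $w=w_\alpha$, which lies in $W^{1,2}_{loc}\cap L^\infty_{loc}$. Take $U'\Subset U$ as in the definition, $\chi\in C_c^\infty(U')$ and $f\in C^\infty(Y)$. Let $\gamma$ run through mollifications of $P\alpha$. They are bounded in $L^\infty\cap W^{1,2}(U')$, and $e:=\|P\alpha-\gamma\|_{L^2(U')}$ tends to zero.

On $X_i$ put $v=J\hat\alpha-\hat\gamma$ and $\xi=d\hat f$. Since $dv(\xi,v)=\ip{\nabla_\xi v}v-\ip{\nabla_vv}\xi$, we have
$$dv(\xi,v)=\tfrac12\,\xi\bigl(|v|^2\bigr)-v\bigl(\ip v\xi\bigr)+\Hess\hat f(v,v).$$
Multiplying by $\hat\chi$ and integrating by parts gives
\begin{equation}\label{identity}
\frac12\int|v|^2\delta(\hat\chi\xi)
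=\int\ip{dv}{\hat\chi\,\xi\wedge v}+\int\ip v\xi\,\delta(\hat\chi v)-\int\hat\chi\Hess\hat f(v,v).
\end{equation}
We let $i\to\infty$ with $\gamma$ fixed. By \eqref{defect}, the left side tends to $\frac12\int w\,\delta(\chi\,df)+O(e^2)$. We treat the three terms on the right in turn.

In the first term, the contribution of $J\hat\alpha$ equals $\int\ip{J\hat\alpha-\theta_i}{\delta(\hat\chi\,\xi\wedge v)}$, which tends to zero by \eqref{wedge}. The contribution of $\hat\gamma$ tends to $-\int\chi\ip{d\gamma}{df\wedge(P\alpha-\gamma)}=O(e)$.

In the second term, $\ip v\xi\sto\ip{P\alpha-\gamma}{df}$. Also $\limsup_i\|\delta(\hat\chi v)\|_2$ is bounded independently of $\gamma$, because $\delta\hat\gamma\sto\delta\gamma$. So this term is $O(e)$ in the limit.

For the third term, \ref{maps} (c) and the Cauchy-Schwarz inequality give
$$\limsup_i\int\hat u\,|\Hess\hat f|\le C_f\int u\quad\text{for all smooth }u\ge0.$$
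Now $|\hat\chi||v|^2$ converges strongly and $\Hess\hat f$ is bounded in $L^2$. Approximating the strong limit by such $u$, we bound the third term in the limit by $C_f\int|\chi|w+O(e^2)$.

Letting $e\to0$ in \eqref{identity}, we obtain
$$\Bigl|\int\chi\ip{dw}{df}\Bigr|\le2C_f\int|\chi|\,w.$$
Thus $|\ip{dw}{df}|\le2C_fw$ almost everywhere. Finitely many $df$ span $T^*Y$, so
$$|dw|\le Cw.$$
The functions $\log(w+\varepsilon)$ are therefore locally $C$-Lipschitz for all $\varepsilon>0$, and the dichotomy follows.

Suppose $w=0$, and let $\psi$ be a smooth two-form with compact support in $U'$. By \eqref{wedge} and \eqref{defect},
$$\Bigl|\int\ip\gamma{\delta\psi}\Bigr|=\lim_i\Bigl|\int\ip{d\hat\gamma}{\hat\psi}\Bigr|
=\lim_i\Bigl|\int\ip{\hat\gamma-\theta_i}{\delta\hat\psi}\Bigr|\le C_\psi\,e.$$
Hence $\int\ip{P\alpha}{\delta\psi}=0$, that is, $P\alpha$ is closed.
\end{proof}

\subsection{Harmonic one-forms}

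We first treat trivial coefficients, where the argument is shortest. Let $\cH\cong H^1(Y,\R)$ be the space of one-forms with $d\alpha=0$ and $\delta\alpha=0$, and put
$$\cH_c:=\{\alpha\in\cH\mid P^2\alpha=-\alpha\},\qquad r:=\dim\cH/\cH_c.$$

\begin{Thm}\label{abelian}
The endomorphism $P$ preserves $\cH_c$, and $\alpha\wedge P\alpha$ is not exact for $0\ne\alpha\in\cH_c$. Every form in $\cH\setminus\cH_c$ is nowhere zero. There is a smooth fibre bundle $Y\to T^r$ such that $H^1(T^r,\R)$ maps isomorphically onto a complement of $\cH_c$.
\end{Thm}

\begin{proof}
Let $\alpha\in\cH$. The harmonic representative of $\hat\alpha$ is $\alpha_i=\hat\alpha-d\varphi_i$, where $\Delta\varphi_i=-\delta\hat\alpha$ and $\int\varphi_i=0$. The function $\delta\hat\alpha$ is bounded and tends to zero in $L^2$. So \ref{maps} (d), (e) give
\begin{equation}\label{lift}
\|\alpha_i-\hat\alpha\|_2\to0,\qquad\|\varphi_i\|_\infty\to0.
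\end{equation}
As $X_i$ is K\"ahler, $J\alpha_i$ is closed. Hence $\alpha$ is admissible.

If $\alpha\in\cH_c$, then $P\alpha$ is closed by Lemma \ref{key}. It is coclosed by \eqref{stokes} applied to $\eta=u\alpha$. So it is smooth and lies in $\cH_c$. Moreover $\int\Lambda(\alpha\wedge P\alpha)=\|\alpha\|_2^2$, so \eqref{stokes} shows that $\alpha\wedge P\alpha$ is not exact unless $\alpha=0$.

If $\alpha\notin\cH_c$, then $|\alpha|^2\ge w_\alpha>0$ everywhere by Lemma \ref{key}. Choose $\tau_1,\dots,\tau_r\in\cH$ with integral periods which span a complement of $\cH_c$. No non-trivial combination of them has a zero. As in Tischler's theorem, they integrate to a submersion $Y\to T^r$, which is a fibre bundle because $Y$ is compact.
\end{proof}

\subsection{Flat bundles}

We recall the facts we need from \cite{Sam}, \cite{Cor}, \cite{Sim}. Let $(E,D)$ be a flat $SL_N(\C)$-bundle on a closed manifold, with a Hermitian metric $k$ of determinant one. Write $D=\nabla+A$, where $\nabla$ is unitary and $A$ is self-adjoint. Flatness gives $d^\nabla A=0$. In a flat frame, $A=-\frac12B$ with $B=k^{-1}dk$. The metric is \textit{harmonic} if $\nabla^*A=0$, or equivalently $\delta B=0$.

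\begin{Fac}\label{corlette}
If $E$ is irreducible, it has a unique harmonic metric of determinant one. If in addition the base is K\"ahler, then $d(JB)=0$ in flat frames.
\end{Fac}

Existence and uniqueness also hold on the weighted manifold $Y$. Indeed, apply them to $Y\times S^1$ with the metric $g+e^{-2V}d\theta^2$, and note that the solution is $S^1$-invariant by uniqueness.

\begin{Thm}\label{nonabelian}
Let $(E,D)$ be a strongly irreducible flat $SL_N(\C)$-bundle on a K\"ahler limit $Y$, with harmonic metric $k$ and $D=\nabla+A$. Then $PA$ is smooth and $P^2A=-A$. The form $\Theta=\frac12(A+\sqrt{-1}PA)$ satisfies $[\Theta\wedge\Theta]=0$, and for every $t\in\R$ the connection
$$D_t=\nabla+(\cos t)A+(\sin t)PA$$
is flat, with harmonic metric $k$.
\end{Thm}

\begin{proof}
We first lift to $X_i$, and then apply Lemma \ref{key} to the matrix entries of $B$.

\begin{Step}[comparing the harmonic metrics]
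The bundle $F_i^*E$ is irreducible. Let $k_i$ be its harmonic metric, $B_i=k_i^{-1}dk_i$ and $h=\hat k^{-1}k_i$. The endomorphism $h$ is positive, with $\det h=1$. In a flat frame, with adjoints taken for $\hat k$, we have
$$dh=hB_i-\hat Bh,\qquad(dh)^*=h(B_i-\hat B).$$
Thus $d\tr h=\tr\bigl(h(B_i-\hat B)\bigr)$. Using $\delta B_i=0$, we get the familiar identity
\begin{equation}\label{trace}
\Delta\tr h=|(dh)h^{-1/2}|^2+\tr(h\,\delta\hat B).
\end{equation}
The section $\delta\hat B$ is bounded and tends to zero in $L^2$. So $\Delta\tr h\ge-C\tr h$, and $m_i:=\sup\tr h$ satisfies $m_i\le C\|\tr h\|_2$ by \ref{maps} (e). Integrating \eqref{trace} gives
$$\|dh\|_2^2\le Cm_i^2\,\|\delta\hat B\|_2.$$
By \ref{maps} (d), $h/m_i$ converges strongly to a non-zero flat endomorphism of $E$. This is a scalar $c>0$ by Schur's lemma. Taking determinants, $m_i^{-N}\to c^N$. Hence $h$ and $h^{-1}$ are uniformly bounded, and
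$$\|B_i-\hat B\|_2\le C\|dh\|_2\to0.$$
\end{Step}

\begin{Step}[vanishing of the defect]
Work in a flat frame over a ball of $Y$. By Step 1 and Fact \ref{corlette}, the form $\lambda(B)$ is admissible for every real linear functional $\lambda$ on $\End\C^N$. Those $\lambda$ for which $w_{\lambda(B)}\equiv0$ form a linear space. Let $\mathfrak a\subset\End\C^N$ be its annihilator. By Lemma \ref{key}, $\mathfrak a$ does not change when the ball is shrunk. So it defines a flat real subbundle of $\End E$.

Suppose that $\lambda$ kills $B(T_yY)$ for one point $y$. Then the continuous function $w_{\lambda(B)}\le|\lambda(B)|^2$ vanishes at $y$, and hence identically. Therefore
$$\mathfrak a_y\subset A(T_yY)\quad\text{for all }y.$$
In particular, the sections of $\mathfrak a$ are self-adjoint and traceless. A local flat section $a$ satisfies $\nabla a+[A,a]=0$. The first summand is self-adjoint and the second is skew-adjoint, so $[A,a]=0$. Thus $\mathfrak a_y$ is a commuting family of self-adjoint operators, and the holonomy permutes its joint eigenspaces. By strong irreducibility there is only one eigenspace, so $\mathfrak a=0$. We conclude that $P^2A=-A$, and that $D(PA)=0$ by Lemma \ref{key}.
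\end{Step}

\begin{Step}[the deformation]
The self-adjoint and skew-adjoint parts of $D(PA)=0$ are
$$d^\nabla(PA)=0,\qquad[A\wedge PA]=0.$$
Applying \eqref{stokes} to $\eta=\tr(sA)$, for sections $s$ of $\End E$, gives $\nabla^*(PA)=0$. So $PA$ is smooth by elliptic regularity. Let $P$ act on two-forms as a derivation. Applied to $[A\wedge PA]=0$, it yields $[PA\wedge PA]=[A\wedge A]$. These identities show that $[\Theta\wedge\Theta]=0$, that $D_t$ has the same curvature as $D$, and that $k$ is harmonic for $D_t$. \qedhere
\end{Step}
\end{proof}

Simpson's argument \cite[\S4]{Sim} now applies on $Y$.

\begin{Cor}\label{rigid}
Let $Y$ be a K\"ahler limit. Every locally rigid, strongly irreducible representation $\pi_1(Y)\to SL_N(\C)$ preserves a non-degenerate Hermitian form. In particular $\pi_1(Y)\not\cong SL_N(\Z)$ for $N\ge3$.
\end{Cor}

\begin{proof}
Take a small $t$ with $t/\pi$ irrational. By rigidity there is a bundle automorphism $s$ carrying $D$ to $D_t$. By the uniqueness of harmonic metrics we may rescale $s$ to be unitary. Then $\nabla s=0$ and $sAs^{-1}=(\cos t)A+(\sin t)PA$. Hence $s\Theta s^{-1}=\zeta\Theta$, where $\zeta=e^{-\sqrt{-1}t}$.

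Since $\zeta$ is not a root of unity, we can attach signs to the eigenvalues of $s$ so that eigenvalues with ratio $\zeta$ get opposite signs. The corresponding involution $\epsilon$ of $E$ is self-adjoint, is $\nabla$-parallel and anticommutes with $A$. So $k(\epsilon\,\cdot,\cdot)$ is $D$-flat.

For $N\ge3$, the standard representation of $SL_N(\Z)$ is locally rigid by Margulis' superrigidity. Its image is Zariski dense in $SL_N(\R)$, so it is strongly irreducible and preserves no non-zero Hermitian form.
\end{proof}

\section{Determining the limits}

\subsection{Locally symmetric case}

\begin{Thm}\label{locsym}
Let $M$ be a closed oriented locally symmetric space of non-compact type. Suppose that a K\"ahler limit $Y$ has a continuous map to $M$ which is non-zero on $H^{\dim M}(M,\R)$. Then the universal cover of $M$ is Hermitian.
\end{Thm}

This gives Theorem \ref{intro2} (i), because a locally Hermitian space has a finite cover which is itself K\"ahler.

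\begin{proof}
After passing to finite covers, $\pi_1(Y)$ surjects onto $\pi_1(M)$, and the latter is a lattice in a product of connected adjoint simple groups $G_j$. By \cite{Cor}, applied to each factor, the given map is homotopic to a weighted harmonic map $f$. The pull-back of the volume form is not exact, so $f$ is a submersion on a non-empty open set.

Fix $j$, and let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition for $G_j$. By Borel density, $\pi_1(Y)$ acts strongly irreducibly on a simple ideal of $\mathfrak g\otimes\C$. The harmonic metric of this flat bundle is the $j$-th component of $f$, composed with a totally geodesic embedding. So $A(T_yY)=\mathfrak p$ at some point $y$.

By Theorem \ref{nonabelian}, $W=\Theta(T_yY\otimes\C)$ is an abelian subspace of $\mathfrak p\otimes\C$, and $W+\overline W=\mathfrak p\otimes\C$. Carlson-Toledo \cite[\S4]{CT} proved that an abelian subspace has dimension at most $\frac12\dim\mathfrak p$, with equality only in the Hermitian case. The assertion follows.
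\end{proof}

\subsection{Three-dimensional case}

We use two known results. The first follows from geometrization and the work of Agol and Wise.

\begin{Fac}[{cf., \cite{AFW}}]\label{topology}
A closed three-manifold with infinite fundamental group has a finite orientable cover which is $S^2\times S^1$, or is a torus bundle over the circle, or has $b_1\ge6$.
\end{Fac}

\begin{Fac}[Baird-Wood \cite{BW}]\label{bairdwood}
Let $u$ be a non-constant complex-valued harmonic function on a connected Riemannian three-manifold, with $\ip{du}{du}=0$ for the complex bilinear pairing. Then $u$ is locally a holomorphic function of a smooth submersion $z$ to a disc in $\C$.
\end{Fac}

\begin{Thm}\label{three}
A three-dimensional K\"ahler limit with infinite fundamental group is finitely covered by $\Sigma\times S^1$, for a closed oriented surface $\Sigma$. Conversely, every such Riemannian product is a K\"ahler limit.
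\end{Thm}

\begin{proof}
The converse is Example \ref{example}. Finite covers of K\"ahler limits are K\"ahler limits, so it is enough to treat the last two cases of Fact \ref{topology}.

\textit{Suppose $b_1(Y)\ge6$.} We have $r\le3$, so $\cH_c\ne0$. The values of $\cH_c$ at a point $y$ form a subspace $L_y\subset T_y^*Y$, on which $P$ induces an orthogonal complex structure. So $\dim L_y$ is $0$ or $2$. Forms outside $\cH_c$ have no zeros, so $\tau_1,\dots,\tau_r$ are independent modulo $L_y$. Hence $r\le1$ and $\dim_\C\cH_c\ge2$.

Choose $\C$-independent $\alpha,\alpha'\in\cH_c$, and put $\phi=\alpha+\sqrt{-1}P\alpha$ and $\phi'=\alpha'+\sqrt{-1}P\alpha'$. Then $\ip\phi\phi=0$ and $\phi\wedge\phi'=0$. In dimension three, our weighted harmonic forms are the ordinary harmonic forms of $e^{-2V}g$. So Fact \ref{bairdwood} applies to the local primitives of $\phi$, and $\phi=b(z)\,dz$ with $b\not\equiv0$ holomorphic. The fibres of the local submersions $z$ fit together into a foliation, since they are tangent to $\ker\phi$ on a dense set.

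As $\phi'$ is closed and $\phi'\wedge dz=0$, the ratio $\phi'/\phi$ is locally a meromorphic function of $z$. It is constant on no open set, by unique continuation. The leaves are therefore components of the fibres of a continuous map $Y\to\mathbb{CP}^1$, so they are circles. By Epstein's theorem they form a Seifert fibration. A finite cover of $Y$ is then an oriented circle bundle over a surface, and $\alpha\wedge P\alpha$ is pulled back from that surface. This form is not exact by Theorem \ref{abelian}. So the Euler number vanishes and the bundle is trivial.

\textit{Suppose $Y$ is a torus bundle.} After a finite cover the monodromy is trivial, or unipotent and non-trivial, or has eigenvalues $\lambda^{\pm1}$ with $\lambda>1$. We exclude the last two possibilities. In both, the cup product vanishes on $H^1(Y,\R)$, so $\cH_c=0$.

\begin{Claim}
There are $\alpha\in\cH$ and a smooth one-form $\beta$ with $\alpha\wedge\beta\not\equiv0$ and $\|\hat\alpha^{1,0}\wedge\hat\beta^{1,0}\|_1\to0$.
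\end{Claim}

In the unipotent case take a basis $\alpha,\beta$ of $\cH$. These forms are pointwise independent by Theorem \ref{abelian}. For their harmonic lifts, $\alpha_i\wedge\beta_i$ is exact, so the holomorphic form $\alpha_i^{1,0}\wedge\beta_i^{1,0}$ is zero. Now use \eqref{lift}.

In the other case we adapt an argument of Beauville \cite{Be}. Let $\alpha\in\cH$ have period group $(\log\lambda)\Z$, and put $d_\alpha=d+\alpha\wedge$. By the Wang sequence, $d_\alpha$ has non-zero first cohomology. So there is $\beta\ne0$ with $d_\alpha\beta=0$ and $d_\alpha^*\beta=0$. The form $\alpha$ is nowhere zero and defines a fibration over the circle with connected fibres. If we had $\beta=u\alpha$, then $du\wedge\alpha=0$ and $\beta$ would come from the circle, where $d_\alpha$ is acyclic. This would force $\beta=0$. Hence $\alpha\wedge\beta\not\equiv0$.

With $\alpha_i=\hat\alpha-d\varphi_i$ as in \eqref{lift}, we have $d_{\alpha_i}=e^{\varphi_i}d_{\hat\alpha}e^{-\varphi_i}$. Thus $e^{\varphi_i}\hat\beta$ is $d_{\alpha_i}$-closed, and
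$$d_{\alpha_i}^*(e^{\varphi_i}\hat\beta)=e^{\varphi_i}\bigl(\delta\hat\beta+\ip{\hat\alpha}{\hat\beta}-2\ip{d\varphi_i}{\hat\beta}\bigr)\to0\quad\text{in }L^2.$$
On functions we have $\|d_{\alpha_i}\psi\|_2\ge c\|\psi\|_2$ with $c>0$ independent of $i$. Otherwise \ref{maps} (d) would produce a non-zero solution of $d_\alpha\psi=0$ on $Y$. So the $d_{\alpha_i}$-harmonic representative $\beta_i$ of $e^{\varphi_i}\hat\beta$ satisfies $\|\beta_i-\hat\beta\|_2\to0$. By the K\"ahler identities for harmonic bundles \cite[\S2]{Sim}, $\beta_i$ is killed by $\bar\partial+\alpha_i^{1,0}\wedge$. The $(2,0)$-part of this equation is $\alpha_i^{1,0}\wedge\beta_i^{1,0}=0$, and the claim follows.

Up to a constant factor, $|\hat\alpha^{1,0}\wedge\hat\beta^{1,0}|^2$ equals $|\hat\alpha\wedge\hat\beta|^2-\ip{J\hat\alpha}{\hat\beta}^2$. So the claim gives $|\ip{P\alpha}\beta|=|\alpha\wedge\beta|$. On the other hand $P\alpha\perp\alpha$, which implies
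$$|\alpha|\,|\ip{P\alpha}\beta|\le|P\alpha|\,|\alpha\wedge\beta|.$$
Hence $w_\alpha=0$ wherever $\alpha\wedge\beta\neq0$. Lemma \ref{key} gives $\alpha\in\cH_c$, a contradiction.
\end{proof}

\subsection{Ricci-flat case}

For Calabi-Yau manifolds the fundamental group carries little information, and we use holonomy in its place. The following statement is local.

\begin{Thm}\label{holonomy}
Let $Y$ be a limit of K\"ahler manifolds with $\Ric\ge K$, and let $U\subset Y$ be a connected open set on which $\Ric_\mu=Kg$. Then $P$ is parallel on $U$, and $U$ is locally the product of a flat manifold and a K\"ahler manifold with complex structure $P$.
\end{Thm}

\begin{proof}
Recall the formula
$$2\Hess u(da,db)=\ip{da}{d\ip{du}{db}}+\ip{db}{d\ip{du}{da}}-\ip{du}{d\ip{da}{db}}.$$
Integrating it by parts against a test function and using \ref{maps} (b), we get $\int\ip{\Hess\hat u}{\hat S}\to\int\ip{\Hess u}S$ for every smooth symmetric tensor $S$. Together with \ref{maps} (c), this shows that $\Hess\hat u-F_i^*\Hess u\to0$ in $L^2$ over compact subsets of $U$. Hence, in the same sense,
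\begin{equation}\label{connection}
\nabla\hat\alpha-F_i^*(\nabla\alpha)\to0\quad\text{for every smooth one-form }\alpha.
\end{equation}
Differentiating $\ip{J\hat\alpha}{\hat\beta}$ and passing to the limit, we find that $\nabla P=0$ on $U$.

Next we compare curvatures. Write $\nabla\alpha=\sum_j\eta_j\otimes e_j$, and regard $T_i=\sum_j\hat\eta_j\otimes\hat e_j$ as a one-form with values in $T^*X_i$. By \eqref{connection} for $\alpha$ and for the $e_j$,
$$\nabla\hat\alpha-T_i\to0,\qquad d^\nabla T_i-F_i^*(R^Y\alpha)\to0.$$
Take one-forms $a,b,\beta$ on $Y$ and $\chi\in C_c^\infty(U)$, and put
$$\Psi_i=\hat\chi\,(\hat a\wedge\hat b-J\hat a\wedge J\hat b)\otimes\hat\beta.$$
Since $X_i$ is K\"ahler, $d^\nabla\nabla\hat\alpha=R^{X_i}\hat\alpha$ is orthogonal to $\Psi_i$. By \eqref{wedge}, $(d^\nabla)^*\Psi_i$ is bounded in $L^2$. Hence $\int\ip{d^\nabla T_i}{\Psi_i}\to0$, and in the limit
$$R^Y(a,b)=R^Y(Pa,Pb)\quad\text{on }U.$$

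The subbundle $\ker(1+P^2)$ and its orthogonal complement are parallel. On the complement $P$ has norm less than one. For $a$ in it, $R^Y(a,b)=R^Y(P^ma,P^mb)\to0$ as $m\to\infty$. The local de Rham decomposition finishes the proof.
\end{proof}

By the Cheeger-Gromoll theorem, the universal cover of a closed Ricci-flat manifold $Y$ is $Z\times\R^m$ with $Z$ compact. The deck group $\Gamma$ preserves this splitting and acts on $\R^m$ through a crystallographic group.

\begin{Cor}\label{CY}
A closed Ricci-flat manifold $Y$, with its normalized volume, is a measured Gromov-Hausdorff limit of compact Ricci-flat K\"ahler manifolds if and only if $Z$ has a $\Gamma$-invariant parallel orthogonal complex structure.
\end{Cor}

\begin{proof}
Suppose $Y$ is such a limit, and apply Theorem \ref{holonomy} with $K=0$ and $U=Y$. On the universal cover, $P$ preserves the parallel one-forms, and hence both factors. As $Z$ has no flat factor, $P^2=-1$ on $Z$.

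Conversely, let $L\subset\R^m$ be the translation lattice of the crystallographic group. Extend the affine action of $\Gamma$ complex linearly to $\C^m$. Then
$$\bigl(Z\times\C^m/\sqrt{-1}\,\varepsilon L\bigr)/\Gamma$$
is a compact Ricci-flat K\"ahler manifold, and it converges to $Y$ as $\varepsilon\to0$.
\end{proof}

\appendix

\section{Approximating maps in unbounded dimension}

\subsection{Review of dimension-free estimates}

The $X_i$ have $\Ric\ge K$ and bounded diameter. We realize their convergence to $Y$ inside one compact metric space.

\begin{Fac}[{Gigli-Mondino-Savar\'e \cite[\S6, \S7]{GMS}}]\label{spectral}
A sequence bounded in $W^{1,2}(X_i)$ has a subsequence which converges strongly in $L^2$ to an element of $W^{1,2}(Y)$. The eigenvalues of $X_i$ converge to those of $(Y,\mu)$. Along a subsequence, orthonormal bases of eigenfunctions $\phi_i^a$ converge strongly to an orthonormal basis of eigenfunctions $\phi^a$ of $Y$.
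\end{Fac}

\begin{Fac}[\cite{FW}, \cite{BGL}]\label{heat}
The heat semigroup $H_t$ of $X_i$ satisfies
$$\|H_th\|_\infty\le C_t\|h\|_2,\qquad\|dH_th\|_\infty\le C_t\|h\|_\infty,$$
where $C_t$ depends only on $t$, $K$ and the diameter.
\end{Fac}

The first bound comes from integrating Wang's Harnack inequality $(H_th(x))^2\le C\,H_t(h^2)(y)$ over $y$. The second is the reverse Poincar\'e inequality of Bakry-Ledoux.

\subsection{Construction of the maps}

We use embeddings by eigenfunctions, an idea of B\'erard-Besson-Gallot.

\begin{proof}[Proof of Proposition \ref{maps}]
By Fact \ref{heat}, for fixed $a$ the functions $\phi_i^a$ are uniformly bounded and uniformly Lipschitz. So they converge uniformly to $\phi^a$. The span of the $\phi^a$ is dense in $C^1(Y)$, so $\Phi=(\phi^1,\dots,\phi^l)$ embeds $Y$ in $\R^l$ for large $l$. Let $\Pi$ be a smooth map from a neighborhood of $\Phi(Y)$ to $Y$ with $\Pi\circ\Phi={\it id}$. For large $i$ put
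$$F_i:=\Pi\circ(\phi_i^1,\dots,\phi_i^l).$$
In the ambient space, the distance from $x$ to $F_i(x)$ tends to zero uniformly. Hence $F_i$ is an $\varepsilon_i$-isometry with $\varepsilon_i\to0$, we have $F_{i*}\mu_i\to\mu$, and the strong convergence of Fact \ref{spectral} is our $\sto$. This gives (d). Any loop in $Y$ is uniformly close to the image of a piecewise geodesic loop in $X_i$, so $F_i$ is surjective on $\pi_1$ for large $i$.

By the Bochner formula, $\Hess\phi_i^a$ is bounded in $L^2$. So $\ip{d\phi_i^a}{d\phi_i^b}$ is bounded in $W^{1,2}$ and has a strong limit along a subsequence. On $X_i$ and on $Y$ alike, the eigenvalues $\lambda_a$ satisfy
$$2\int\ip{d\phi^a}{d\phi^b}\phi^c=(\lambda_a+\lambda_b-\lambda_c)\int\phi^a\phi^b\phi^c.$$
This identifies the limit as $\ip{d\phi^a}{d\phi^b}$. Now (a) and (b) follow from the chain rule for the function $u\circ\Pi$.

The Bochner formula on $X_i$ also gives
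\begin{multline*}
\int\hat\chi\bigl(|\Hess\hat u|^2+\Ric(d\hat u,d\hat u)\bigr)\\
=\int\Bigl(\tfrac12|d\hat u|^2\Delta\hat\chi+\hat\chi(\Delta\hat u)^2+\Delta\hat u\,\ip{d\hat\chi}{d\hat u}\Bigr).
\end{multline*}
The same identity holds on $Y$ with $\Ric_\mu$, and the right sides converge by (a) and (b). This proves (c).

For (e), note that $\Delta h\ge-Ch$ implies $h\le e^{C}H_1h$, and that in general $\|h-H_th\|_\infty\le t\|\Delta h\|_\infty$. Both assertions then follow from Fact \ref{heat}.

Finally, let $Y'\to Y$ be a finite connected cover, and let $F_i'\colon X_i'\to Y'$ be obtained by pulling it back along $F_i$. Choose $\rho>0$ such that balls of radius $10\rho$ in $Y$ lift isometrically. For large $i$, $F_i$ sends each path of length less than $2\rho$ into such a ball. By lifting minimal geodesics, we see that $d(x,x')$ and $d(F_i'x,F_i'x')$ differ by at most $\varepsilon_i$ whenever one of them is less than $\rho$. Subdividing geodesics, first in $Y'$ and then in $X_i'$, shows that $X_i'$ is connected and that $F_i'$ is a $C\varepsilon_i$-isometry. The normalized measures converge sheet by sheet. The $X_i'$ are K\"ahler with $\Ric\ge K$, so $Y'$ is a K\"ahler limit.
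\end{proof}

\end{document}
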